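\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hfill\rule{6pt}{6pt}\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\title{The expansions of Pythagorean triples\\ with prime hypotenuse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every primitive Pythagorean triple has an address on the Berggren--Barning
ternary tree. We prove that additive statistics of this address cannot
detect whether the hypotenuse is prime: their distributions over all triples
with hypotenuse at most $X$, and over those with prime hypotenuse, agree to
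within $O((\log X)^{-1/5})$ in total variation. This is an analogue, for the
continued fractions of Gaussian primes, of theorems of Drmota, Mauduit and
Rivat on the digits of primes. We find the limit law of the length of the
address, which was asked for by Romik, in both ensembles. It follows that the
depths of triples with prime hypotenuse are equidistributed to every modulus,
and that almost every level of the tree contains such a triple. We also show
that the Euclidean algorithm is Gaussian on the pairs $(m,n)$ with $m^2+n^2$
prime.
\end{abstract}

\section{Introduction}

A theorem of Berggren \cite{berggren} and Barning \cite{barning} arranges the
primitive Pythagorean triples (PPTs) in a ternary tree. We use it in the
following form. A PPT with $a$ odd can be written uniquely as
$(a,b,c)=(m^2-n^2,2mn,m^2+n^2)$, with $m>n>0$ coprime and of opposite parity.
We identify it with $z=(m,n)=m+ni$, so that $c=|z|^2$. Put
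$$ A_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
A_2=\begin{pmatrix}2&1\\1&0\end{pmatrix},\qquad
A_3=\begin{pmatrix}2&-1\\1&0\end{pmatrix}. $$
Then there is a unique word $\bd=d_1\ldots d_\ell$ over $\{1,2,3\}$ with
$$ z=A_{\bd}\binom21,\qquad A_{\bd}=A_{d_1}\cdots A_{d_\ell}. $$
We call $\bd$ the \emph{expansion} of $z$. Its length $\ell=\ell(z)$ is the
depth of $z$ in the tree. Exchanging $a$ and $b$ exchanges the digits 1 and 3,
so we only consider triples with $a$ odd.

Romik \cite{romik} found the dynamical system that generates these
expansions. He asked for the limiting distribution of the length of a random
PPT, and for extensions to general cost functions. The most classical family
of PPTs is Fermat's, which has one triple for each prime hypotenuse
$p\equiv1\pmod 4$. This suggests several questions.

\begin{itemize}
\item Does the length of a random PPT have a limit law? {\it (Yes, a stable
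law of index 1.)}
\item Does this law, or the law of any other cost, change when the hypotenuse
is required to be prime? {\it (No.)}
\item Do half of the prime hypotenuses lie at even depth? {\it (Yes.)}
\item Does every level of the tree contain a prime hypotenuse? {\it (Almost
every level does.)}
\end{itemize}

A \emph{cost} is a function $S$ from words to $\Z^D$, bounded by a polynomial
in the length of the word, such that
\begin{equation}\label{eq:cost}
S(\bd\bd')=S(\bd)+S(\bd')\qquad\textrm{whenever $\bd$ ends with the digit 2.}
\end{equation}
Thus we cut the expansion after each 2, give the pieces arbitrary values of
polynomial growth, and add. The length and the vector of digit counts are
costs. So, up to an additive constant, is any sum $\sum_j\phi(a_j)$ over the
partial quotients of $m/n$, with $\phi$ integer-valued and of polynomial
growth (see section 2.1).

Let $\PP_X$ be the uniform probability measure on the triples with $c\le X$,
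and $\PP'_X$ the uniform measure on those with $c\le X$ and $c$ prime. Our
main result is the following.

{\it\paragraph{Theorem 1.} For every cost $S$,
$$ \sup_{E\subset\Z^D}\big|\PP'_X(S\in E)-\PP_X(S\in E)\big|
\ll_S(\log X)^{-1/5}. $$
}

Some restriction on $S$ is needed, since a finite automaton reading the
expansion can compute $c$ modulo 5. Theorem 1 transfers every limit law for
costs to the primes. For the length, the law is Landau's stable distribution.
Its density $\varrho$ is continuous and positive, and its characteristic
function is $\exp(-\frac\pi2|t|-it\log|t|)$.

{\it\paragraph{Theorem 2.} There is a constant $B$ with the following
property. Put $b_X=\frac4{\pi^2}\log X$ and $a_X=b_X(\log\log X+B)$. Then
$$ \sum_{k\in\Z}\left|\PP'_X(\ell=k)-\frac1{b_X}\,
\varrho\Big(\frac{k-a_X}{b_X}\Big)\right|\xrightarrow[X\to\infty]{}0, $$
and the same holds with $\PP_X$ in place of $\PP'_X$.
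}

{\it\paragraph{Corollary 3.} For all integers $q\ge1$ and $j$ we have
$\PP'_X(\ell\equiv j\bmod q)\to1/q$. The set of levels of the tree that
contain a triple with prime hypotenuse has natural density one.
}

{\it\paragraph{Theorem 4.} Let $s(z)$ be the number of divisions in the
Euclidean algorithm for $(m,n)$. There is a constant $\sigma>0$ such that,
under $\PP'_X$,
$$ \frac{s(z)-\frac{6\log2}{\pi^2}\log X}{\sigma\sqrt{\log X}} $$
converges in distribution to a standard normal variable.
}

\paragraph{Example.} The triple $(65,72,97)$ has $z=(9,4)$ and expansion
$21$. Here $9/4=[2;4]$, while $22^2\equiv-1\pmod{97}$ and $97/22=[4;2,2,4]$.
In general, if $\nu^2\equiv-1\pmod p$ and $0<\nu<p/2$, the continued fraction
of $p/\nu$ is a palindrome whose second half is that of $m/n$. This is the
basis of the Hermite--Serret algorithm for writing $p$ as a sum of two
squares \cite{brillhart}. Theorem 4 gives the distribution of the number of
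steps in that algorithm.

\bigskip
For fractions with no primality condition, the Gaussian law for the Euclidean
algorithm is due to Hensley \cite{hensley}. It was extended to general costs
by Baladi and Vall\'ee \cite{bv}, and Bettin and Drappeau \cite{bd} obtained
stable laws for large costs. The part of Theorem 2 concerning $\PP_X$ is the
expected counterpart of these results. For the digits of primes in an integer
base, equidistribution of the digit sum in residue classes was Gelfond's
problem, solved by Mauduit and Rivat \cite{mr}. The local limit law is due to
Drmota, Mauduit and Rivat \cite{dmr}.

For Gaussian primes, earlier distribution theorems reach the two ends of the
expansion. The first digits depend on $\arg z$, and Huang, Liu and Rudnick
\cite{hlr} count primes in almost all sectors of angle $X^{-3/5+\epsilon}$.
This covers about three fifths of the expansion. The last digits depend on
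$\nu/p$, which is equidistributed by the theorem of Duke, Friedlander and
Iwaniec \cite{dfi}. One function of the whole continued fraction, the Jacobi
symbol, was treated by Friedlander and Iwaniec \cite{fi} by means of its
twisted multiplicativity. A general cost has no such property.

Our proof compares two factorizations of $z$. The sieve writes $z=uw$ in
$\Z[i]$, and the tree writes $z=A_{\bd}v$. We cut the expansion so that $v$ is
slightly larger than $w$. Then $v=gy$, where $y$ is a short vector and $g$ is
an integer matrix of determinant $\pm|w|^2$. The matrices that occur are
numerous enough that, after Cauchy's inequality, we may sum over \emph{all}
integer matrices $g$ of the same size. That sum is easy to estimate.

Several of the ingredients are borrowed. The sieve follows \cite{dfi}.
Factoring matrix products to create bilinear forms is a device of Bourgain and
Kontorovich \cite{bk}. Our use of Hecke characters follows Matom\"aki and
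Radziwi\l\l\ \cite{mrad} and J\"arviniemi and Ter\"av\"ainen \cite{jt}. A
divisor count similar to the one in section 4.3 is used by Grimmelt and
Merikoski \cite{gm}, and congruence transfer operators like those of section 3
appear in \cite{bgs}.

Section 2 describes how to cut expansions. Section 3 shows that costs are
independent of residue classes. Section 4 contains the bilinear estimates,
from which Theorem 1 is deduced in section 5. The limit laws are proved in
section 6, and section 7 lists some open problems. We write $e(x)=e^{2\pi ix}$.
The letter $\delta$ denotes a small positive absolute constant, which may
change from line to line.

\section{Blocks and cones}

\subsection{The block expansion}

Let $\cC=\{(m,n)\in\mathbb R^2:m>n>0\}$. Let $\cV$ be the set of primitive
vectors of $\Z^2$ with coordinates of opposite parity. The set of triples is
$\cT=\cV\cap\cC$. The matrices $A_d$ preserve $\cV$, and act on the slope
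$t=n/m$ by
$$ F_1(t)=\frac t{1+2t},\qquad F_2(t)=\frac1{2+t},\qquad F_3(t)=\frac1{2-t}. $$
We write $F_{\bd}=F_{d_1}\circ\cdots\circ F_{d_\ell}$. A word is
\emph{complete} if it is empty or ends with 2. A \emph{block} is a word
$\bb=\be2$ with $\be$ a word over $\{1,3\}$.

With $E_a=\mat a110$ we have
$$ A_2=E_2,\quad A_1E_a=E_{a+2},\quad A_3E_a=E_1E_1E_{a-1},\quad
E_aE_0E_{a'}=E_{a+a'}. $$
By induction, if $\bd$ is complete then $A_{\bd}$ is a product of matrices
$E_a$ with $a\ge1$. So the partial quotients of $A_{\bd}v$, for $v\in\cT$, are
the indices of these factors followed by the partial quotients of $v$. Also,
each digit increases the sum of the partial quotients by 1 or 2. This
justifies the examples of costs given above.

For complete $\bd$, let $m(\bd)$ be the upper left entry of $A_{\bd}$, which
is its largest entry. For complete words, $t\in[0,1]$ and
$v\in\overline\cC$ we have
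\begin{gather*}
|F_{\bd}'(t)|\asymp m(\bd)^{-2},\qquad |F_{\bd}''|\le2|F_{\bd}'|,\qquad
|A_{\bd}v|\asymp m(\bd)|v|,\\
m(\bd)m(\bd')\le m(\bd\bd')\le2m(\bd)m(\bd').
\end{gather*}
Every block has $m(\bb)\ge2$. In the coordinates $(m-n,n)$ the matrices
$A_1^k$, $A_2$, $A_3^l$ become
\begin{equation}\label{eq:positive}
\mat1{2k}01,\qquad\mat1211,\qquad\mat10l1 .
\end{equation}
Hence, if the maximal runs of 1's and of 3's in $\bb$ have lengths $k_i$ and
$l_j$ respectively, then
\begin{equation}\label{eq:runs}
m(\bb)\ge\prod_i(2k_i)\prod_jl_j .
\end{equation}
The two kinds of run alternate, and $2^{-1.9}\zeta(1.9)^2<1$. Therefore
\begin{equation}\label{eq:tail}
\sum_{\bb}m(\bb)^{-1.9}<\infty .
\end{equation}

The map $\hat T$ with inverse branches $F_1,F_2,F_3$ preserves the measure
$dt/(t(1-t))$, and is conservative and ergodic \cite{romik}. Its first return
map to $F_2((0,1))$ is conjugate by $F_2$ to the map $G$ whose inverse
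branches are the $F_{\bb}$. Pulling back the measure, we see that $G$
preserves the density $h(t)=1/(1+t)$. That is,
\begin{equation}\label{eq:invariant}
\sum_{\bb}|F_{\bb}'(t)|\,h(F_{\bb}(t))=h(t).
\end{equation}

\subsection{Dissecting the plane}

{\it\paragraph{Lemma 5.} For $M,K\ge1$ there is a set $\cD(M,K)$ of $O(KM)$
matrices with the following properties. Each has the form
$\gamma=\varepsilon A_{\bd}$, where $\varepsilon$ is one of the eight
symmetries of the square and $\bd$ is complete with $M<m(\bd)^2\le KM$. The
cones $\gamma\cC$ are disjoint, and the directions they do not cover have
total angle $O(K^{-1/20})$.
}

\paragraph{Proof.} For almost every slope, take the shortest complete prefix
$\bd=\bd'\bb$ of its expansion with $m(\bd)^2>M$. Keep it if $m(\bd)^2\le KM$,
and apply the symmetries. Each retained cone has angle $\gg1/(KM)$, which
bounds their number.

If $\bd$ is rejected then $m(\bb)^2>KM/(4m(\bd')^2)$. By \eqref{eq:tail}, this
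happens on a proportion $O((m(\bd')^2/KM)^{1/20})$ of the interval
$F_{\bd'}((0,1))$. Along any one expansion, $m(\bd')$ at least doubles with
each block. So summing over the $\bd'$ with $m(\bd')^2\le M$ gives
$O(K^{-1/20})$.
\qed

{\it\paragraph{Lemma 6.} Let $1\le J\le U$ and $x\le U$. Let $\psi$ be a step
function on the circle with $|\psi|\le1$, at most $J$ jumps, and mean
$\overline\psi$. For each class $a\in\Z[i]/4\Z[i]$,
$$ \sum_{u\equiv a,\ 0<|u|^2\le x}\psi(\arg u)
=\frac{\pi x}{16}\,\overline\psi+O\big(U(J/U)^\delta\big). $$
}

\paragraph{Proof.} Use $\cD(M,K)$ with $M=(JU)^{1/2}$ and $K=(U/J)^{1/8}$.
The part of the disc in a cone $\gamma\cC$ is the image under $\gamma$ of a
convex set of diameter $O((U/M)^{1/2})$. So the number of points of the class
in it is one sixteenth of its area, with an error $O((U/M)^{1/2})$. These
errors total $O(U(J/U)^{1/8})$. The cones that contain no jump cover all but
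an angle $O(K^{-1/20}+J/M)$. Subtracting from the count for the whole disc,
we find that $O(U(J/U)^\delta)$ points lie outside them.
\qed

\section{Costs and residue classes}

Fix $\theta\in\mathbb R^D$ and put $f(\bd)=e(\theta\cdot S(\bd))$. We regard
$f$ also as a function on $\cT$, and extend it by zero to $\Z^2$. By
\eqref{eq:cost},
\begin{equation}\label{eq:mult}
f(A_{\bd}v)=f(\bd)f(v)\qquad(\bd\textrm{ complete},\ v\in\cT).
\end{equation}
The estimates of this section and the next are uniform in $\theta$ and $S$.

For $q$ divisible by 4, let $\cV_q$ be the image of $\cV$ modulo $q$. Let
$H_q$ be the space of functions on $\cV_q$ that sum to zero over each class
modulo 4, with the $\ell^2$ norm. The operators
$\rho(\bd)\psi=\psi\circ A_{\bd}$ are unitary on $H_q$. A \emph{cell} is a
subset of $\cC$ defined by restricting $|v|$ and the slope of $v$ to
intervals.

{\it\paragraph{Lemma 7.} Let $N\ge2$, let $R$ be a cell in the disc
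$|v|\le N$, and let $\psi\in H_q$ satisfy $|\psi|\le1$. Then
$$ \sum_{v\in\cT\cap R}f(v)\psi(v)\ll qN^2\exp(-\delta\sqrt{\log N}). $$
}

\subsection{A spectral gap}

We first show that for $x\in H_q$ and $|\zeta_1|=|\zeta_2|=|\zeta_3|=1$,
\begin{equation}\label{eq:gap}
\|\zeta_2x+\zeta_1\rho(1)x+\zeta_3\rho(3)x\|\le(3-\delta)\|x\|.
\end{equation}
The matrices $A_1$ and $A_3$ generate the theta group $\Theta$, because
$A_1^{-1}A_3$ is multiplication by $i$. This group has index 3 in $SL_2(\Z)$
and is transitive on $\cV$.

An eigenfunction of $\Theta$ on $\cV_q$ is therefore nonzero at $(1,0)$, and
is determined up to a scalar by its eigenvalues. Since $A_1$ fixes $(1,0)$,
the eigenvalue of $A_1$ is 1. The eigenvalue of $i$ is a fourth root of unity.
The four possibilities are realized by the powers of $\chi_4(m)+i\chi_4(n)$,
where $\chi_4$ is the nontrivial character modulo 4. These are orthogonal to
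$H_q$. So every irreducible constituent of $H_q$ has dimension at least 2.

Let $\|x\|=1$. By Schur's orthogonality relations, the $\Theta$-invariant
component of $x\otimes\overline x$ has squared norm at most $1/2$. Selberg's
theorem implies that $\Theta$ has property $(\tau)$ for congruence subgroups
\cite[Chapter 4]{lubotzky}. This means that, in a unitary representation
factoring through reduction modulo any $q$, a unit vector orthogonal to the
invariants is moved at least $\delta$ by one of the generators. Applying this
to the other component of $x\otimes\overline x$ gives
$|\langle\rho(d)x,x\rangle|\le1-\delta$ for $d=1$ or $d=3$. This proves
\eqref{eq:gap}.

\subsection{The transfer operator}

For $s=1+i\tau$ and a Lipschitz function $\Phi:[0,1]\to H_q$, put
$$ (\mathcal L\Phi)(t)=\sum_{\bb}f(\bb)\,|F_{\bb}'(t)|^s\,
\rho(\bb)\Phi(F_{\bb}(t)). $$
By \eqref{eq:invariant}, $\mathcal L$ does not increase the norm
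$\|\Phi\|_*=\sup_t\|\Phi(t)\|/h(t)$. The distortion bounds of section 2.1
give
\begin{equation}\label{eq:lip}
\mathrm{Lip}(\mathcal L^n\Phi)\ll|s|\,\|\Phi\|_*+4^{-n}\mathrm{Lip}(\Phi).
\end{equation}
Let $T$ be at least a large constant times $|s|$, and suppose that
$\|\Phi\|_*\le1$ and $\mathrm{Lip}(\Phi)\le T$. Write $\bd$ for a word of $n$
blocks. Then
$$ \frac{\mathcal L^{n+1}\Phi(t)}{h(t)}=\sum_{\bd}\sum_{\bb}
p(\bd\bb)\,\zeta(\bd\bb)\,\rho(\bb)x_{\bd}+O(4^{-n}T). $$
Here $x_{\bd}=\rho(\bd)(\Phi/h)(F_{\bd}(0))$ has norm at most 1, the
$\zeta(\bd\bb)$ have modulus 1, and the weights
$p(\bd\bb)=|F'_{\bd\bb}(t)|h(F_{\bd\bb}(t))/h(t)$ have sum 1.

For each $\bd$, each of the blocks $2$, $12$, $32$ carries a proportion
$\gg1$ of the weight. We also have $\rho(12)=\rho(2)\rho(1)$ and
$\rho(32)=\rho(2)\rho(3)$. So \eqref{eq:gap} gives
$\|\mathcal L^{n+1}\Phi\|_*\le1-\delta$, when $n$ is a large constant times
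$\log T$. By \eqref{eq:lip}, also
$\mathrm{Lip}(\mathcal L^{n+1}\Phi)\le(1-\delta)T$. Iterating, we obtain for
every $\Phi$
\begin{equation}\label{eq:decay}
\|\mathcal L^k\Phi\|_*\ll e^{-\delta k/\log T}
\big(\|\Phi\|_*+\mathrm{Lip}(\Phi)/T\big).
\end{equation}

\paragraph{Proof of Lemma 7.} Let $Z=\exp(\delta_1\sqrt{\log N})$, with
$\delta_1$ small. With an error $O(N^2/Z)$, replace the indicator of $R$ by
$\chi(|v|/N)\phi(t)$, where $t$ is the slope of $v$. Here $\chi$ and $\phi$
are smooth with $j$-th derivatives $O_j(Z^j)$, and $\chi$ is supported in
$[1/Z,2]$. By Mellin inversion,
$$ \chi(x)=\int\tilde\chi(\tau)\,x^{-2-2i\tau}d\tau,\qquad
\tilde\chi(\tau)\ll\min\big(1,(Z/|\tau|)^3\big). $$

Each $v\in\cT$ is uniquely $A_{\bb_1}\cdots A_{\bb_k}v_{\be}$, where $v_{\be}$
has expansion $\be$ over $\{1,3\}$. The first coordinate of $v_{\be}$ is
$m(\be2)$. Only $k\ll\log N$ can occur. By \eqref{eq:tail}, the number of $v$
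with $|v|\le2N$ and given $k$ is at most $N^{1.9}e^{O(k+1)}$. So the terms
with $k\le\delta\log N$ contribute $O(N^{1.95})$.

For a fixed $k$, put $\Phi(t)=\phi(t)(1+t^2)^{-s}\psi$ and let $t_{\be}$ be
the slope of $v_{\be}$. By \eqref{eq:mult}, the sum over the $v$ with $k$
blocks is
$$ \sum_vf(v)\psi(v)\phi(t)|v|^{-2s}
=\sum_{\be}f(\be)\,m(\be2)^{-2s}\,(\mathcal L^k\Phi)(t_{\be})(v_{\be}). $$
This is $O(q)$ for all $\tau$, which is enough for $|\tau|>Z^3$. For
$|\tau|\le Z^3$, \eqref{eq:decay} with $T\asymp Z^3$ bounds it by
$O(qe^{-\delta k/\log Z})$. Multiply by $N^2|\tilde\chi(\tau)|$, integrate,
and sum over $k>\delta\log N$. The lemma follows if $\delta_1$ is small
enough.
\qed

\section{Bilinear sums}

\subsection{The statement}

Let $X$ be large, and put
$$ L=\exp((\log X)^{1/100}),\quad P=\exp((\log X)^{3/4}),\quad
r=\lceil10\log\log X\rceil. $$
We also need the integers
$$ K=\lceil L\rceil^\kappa,\qquad Q=K^\kappa,\qquad Z=Q^\kappa,\qquad
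Y=Z^\kappa, $$
where $\kappa$ is a large fixed integer. The constants $\delta$, and the
exponents written $K^{O(1)}$, do not depend on $\kappa$.

Call $w\in\cV$ \emph{admissible} if it has at most $r+1$ prime factors in
$\Z[i]$. A nonzero Gaussian integer of norm at most $X^{10}$ has at most $L$
admissible divisors. At most $L$ admissible elements have any given norm.

Divide $\cA=\{X/2<|z|^2\le X\}$ into $K$ annuli of equal area. For a function
$F$ on $\cV$ and $z\in\cV\cap\cA$, let $F^0(z)$ be the average of $F$ over the
points of $\cV$ in the same annulus and the same class modulo 4 as $z$. Put
$\widetilde F=F-F^0$ on $\cV\cap\cA$, and $\widetilde F=0$ elsewhere.

{\it\paragraph{Proposition 8.} (i) If $1/2\le W\le X^{1/2}/P$, then
$$ \sum_{\substack{w\textrm{ admissible}\\W<|w|^2\le2W}}
\Big|\sum_{u\in\Z[i]}\widetilde f(uw)\Big|\ll X/L. $$
(ii) If $P\le W\le X^{1/3}/P$, $W<W'\le2W$ and $|\alpha(u)|\le1$, then
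$$ \sum_{u\in\Z[i]}\alpha(u)
\sum_{\substack{w\in\cV\textrm{ prime}\\W<|w|^2\le W'}}\widetilde f(uw)
\ll X/L. $$
}

Suppose first that $W\le\exp((\log X)^{1/4})$ in (i). With $q=4|w|^2$, the
indicator of $w\mid z$ on $\cV_q$ is a function of $z\bmod4$ plus a bounded
$\psi\in H_q$. The first part contributes zero. For the second part, apply
Lemma 7 to $f$. To handle $f^0$, apply it with $\theta=0$ in each octant,
annulus and class modulo 4. The result is $O(KqXe^{-\delta\sqrt{\log X}})$ for
each $w$, which suffices. From now on we assume $W>\exp((\log X)^{1/4})$.

\subsection{Cutting the expansion}

Put
$$ U=X/W,\qquad M'=U/Y,\qquad M=M'/K^2,\qquad \cD=\cD(M,K). $$
Choose $N\asymp(X/M)^{1/2}$ so that $|v|\le N$ whenever $\gamma\in\cD$,
$v\in\cC$ and $|\gamma v|^2\le2X$. Then $N^2\asymp K^2WY$.

Divide $\{v\in\cC:|v|\le N\}$ into $Q^2$ cells, using $Q$ equal intervals for
$|v|$ and $Q$ for the slope. For $v\in\cT$ with $|v|\le N$, let $f^\sharp(v)$
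be the average of $f$ over the points of $\cT$ in the same cell and the same
class modulo 4. Put $f^\flat=f-f^\sharp$ at these points, and $f^\flat=0$ at
all others. For $1\le\Delta\ll Y$, any class $v_0\bmod\Delta$ and any
rectangle $R$, we claim that
\begin{equation}\label{eq:uniform}
\sum_{v\in R,\ v\equiv v_0\ (\Delta)}f^\flat(v)\ll\frac{N^2}{\Delta^2Q}.
\end{equation}
The cells have diameter $O(N/Q)$, so those that meet the boundary of $R$
contribute at most this amount. On a cell inside $R$, split the indicator of
the class into a function modulo 4 and an element of $H_{4\Delta}$. The first
contributes zero. The second is handled by Lemma 7, for the given $\theta$ and
for $\theta=0$. The saving $\exp(-\delta(\log X)^{1/8})$ beats any fixed power
of $Y$, so \eqref{eq:uniform} holds.

Let $z=A_{\bd}v$ with $A_{\bd}\in\cD$, $v\in\cT$ and $|v|\le N$. Define
$$ \varphi^\flat(z)=f(\bd)f^\flat(v),\qquad
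\varphi^\sharp(z)=f(\bd)f^\sharp(v), $$
and let both functions vanish at all other $z$. By \eqref{eq:mult} and Lemmas
5 and 6, $f=\varphi^\flat+\varphi^\sharp$ at all but $O(XK^{-\delta})$ points
of $\cA$.

On $\cV$, the value $\varphi^\sharp(z)$ depends only on $\bd$, the cell of
$A_{\bd}^{-1}z$, and the class $a$ of $z$ modulo 4. Divide $\cA$ into $Z$
\emph{thin} annuli of equal area. Before determining the cell, move $z$
radially to the outer circle of its thin annulus. (An average over an empty
set is taken to be zero.) This has an effect only when $|v|$ is within
$O(N/Z)$ of a multiple of $N/Q$. The number of points affected is
$O(KM\cdot QN^2/Z)=O(X/K)$. Subtracting $f^0$, we obtain
\begin{equation}\label{eq:split}
\widetilde f(z)=1_{\cA}(z)\varphi^\flat(z)+1_{\cV}(z)\Psi_a(z),
\qquad a=z\bmod4,
\end{equation}
with $O(XK^{-\delta})$ exceptions. Here $\Psi_a$ is bounded and supported on
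$\cA$. On each thin annulus it is a step function of $\arg z$, with
\begin{equation}\label{eq:jumps}
J\ll KMQ\le UQ/Y
\end{equation}
jumps. The exceptions contribute $O(LXK^{-\delta})=O(X/L)$ to the sums in
Proposition 8. We treat the two terms of \eqref{eq:split} in turn.

\subsection{The oscillating part}

Let $\cD'=\cD(M',K)$. Regard multiplication by $w$ as an integer matrix. Call
a pair $(\eta,w)$, with $\eta\in\cD'$, \emph{good} if $w\eta\cC$ lies in a
single cone $\gamma\cC$ with $\gamma\in\cD$.

Fix $w$. At most $O(KM)$ of the cones $w\eta\cC$ contain an edge of a cone of
$\cD$, and their total angle is $O(KM/M')=O(1/K)$. The other cones that are
not good lie in the set that $\cD$ does not cover. By Lemmas 5 and 6, all but
$O(UK^{-\delta})$ of the $u$ with $|u|^2\le U$ therefore have the form
$$ u=\eta y,\qquad(\eta,w)\textrm{ good},\quad y\in\Z^2\cap\cC,\quad
|y|^2\ll Y. $$
We discard the other $u$. For a good pair put
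$$ g=g(\eta,w)=\gamma^{-1}w\eta. $$
This is an integer matrix with $|\det g|=|w|^2$, and
\begin{equation}\label{eq:key}
\varphi^\flat(w\eta y)=\xi(\eta,w)f^\flat(gy),\qquad|\xi(\eta,w)|\le1.
\end{equation}
For $y\in\overline\cC$ we have $|gy|\ll K^{3/2}W^{1/2}|y|$. So $g$ belongs to
the set $\mathcal G$ of all integer matrices with entries in
$[-\Gamma,\Gamma]$, for some $\Gamma\asymp K^{3/2}W^{1/2}$.

To separate the variables in the condition $w\eta y\in\cA$, sort $w$ and
$\eta$ into $K^{O(1)}$ classes. Within a class, $|w|^2$ and the function
$y\mapsto|\eta y|^2$ on $\cC$ are to be fixed up to a factor $1+O(1/K)$. For
each pair of classes we may then replace the condition by $y\in\mathcal Y$,
for a fixed set $\mathcal Y$ of vectors with $|y|^2\ll Y$. The total error is
$O(X/K)$. It remains to bound the sum over one pair of classes. This takes two
estimates.

\paragraph{Correlations.} Put
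$C(y,y')=\sum_{g\in\mathcal G}f^\flat(gy)\overline{f^\flat(gy')}$. We claim
that for $k=1,2$,
\begin{equation}\label{eq:corr}
\sum_{y,y'\in\mathcal Y}|C(y,y')|^k\ll\Gamma^{4k}Y^2Q^{-1/8}.
\end{equation}
We may assume that $y'$ is primitive, since otherwise $C(y,y')=0$. Let
$\Delta=|\det(y,y')|$. There are $O(Y^2Q^{-1/8})$ pairs with
$\Delta\le YQ^{-1/4}$. Indeed, either $|y'|\le Y^{1/2}Q^{-1/8}$, or $y$ lies
in a strip of width $O(Y^{1/2}Q^{-1/8})$. For these pairs we use the trivial
bound.

For any other pair, fix $gy'$, which takes $O(N^2)$ relevant values. Each row
of $g$ is then determined up to an integer multiple of $y'$ rotated by a right
angle. So $gy$ runs once through the points of a class modulo $\Delta$ in a
rectangle. By \eqref{eq:uniform} and $N^2\ll\Gamma^2Y$, we get
$C(y,y')\ll N^4/(\Delta^2Q)\ll\Gamma^4Q^{-1/2}$. This proves \eqref{eq:corr}.

\paragraph{Multiplicities.} Take $k=1$ in case (i) and $k=2$ in case (ii). In
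both cases $W^k\le M'$. Let $n(g_1,\ldots,g_k)$ be the number of
$(\eta,w_1,\ldots,w_k)$ such that each $(\eta,w_j)$ is good and
$g(\eta,w_j)=g_j$. We claim that
\begin{equation}\label{eq:multiplicity}
\sum_{g_1,\ldots,g_k}n(g_1,\ldots,g_k)^2\ll K^{O(1)}M'^2.
\end{equation}
Since $g_j$ determines $|w_j|$, there are at most $L$ possibilities for each
$w_j$. By Cauchy's inequality, the left side is at most $L^k$ times the number
of $(\eta,\eta',w_1,\ldots,w_k)$ with $g(\eta,w_j)=g(\eta',w_j)$ for all $j$.

For such a tuple, $w_j\eta\eta'^{-1}w_j^{-1}$ is an integer matrix. Write the
map $\eta\eta'^{-1}$ as $u\mapsto\beta_1u+\beta_2\overline u$, with
$2\beta_1,2\beta_2\in\Z[i]$. Its conjugate by $w_j$ is
$$ u\mapsto\beta_1u+\beta_2(w_j/\overline w_j)\,\overline u. $$
As $w_j\in\cV$ is coprime to $\overline w_j$, we deduce that
$\overline w_j\mid2\beta_2$. If $\beta_2\ne0$, this leaves at most $L$ choices
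for each $w_j$. If $\beta_2=0$, then $\eta\eta'^{-1}$ is multiplication by a
unit. The number of tuples is thus $O(L^k|\cD'|^2+W^k|\cD'|)$. Since
$|\cD'|\ll KM'$, this proves \eqref{eq:multiplicity}.

\medskip
We now combine the two estimates. In case (i), by \eqref{eq:key}, the sum is
at most
\begin{align*}
\sum_gn(g)\Big|\sum_{y\in\mathcal Y}f^\flat(gy)\Big|
&\le\Big(\sum_gn(g)^2\Big)^{1/2}\Big(\sum_{y,y'}|C(y,y')|\Big)^{1/2}\\
&\ll K^{O(1)}M'WYQ^{-1/16}=K^{O(1)}XQ^{-1/16}.
\end{align*}
In case (ii), first apply Cauchy's inequality to the $O(KU)$ pairs $(\eta,y)$.
The square of the sum is
\begin{align*}
&\ll KU\sum_{g_1,g_2}n(g_1,g_2)
\Big|\sum_{y\in\mathcal Y}f^\flat(g_1y)\overline{f^\flat(g_2y)}\Big|\\
&\le KU\Big(\sum_{g_1,g_2}n(g_1,g_2)^2\Big)^{1/2}
\Big(\sum_{y,y'}|C(y,y')|^2\Big)^{1/2}\ll K^{O(1)}X^2Q^{-1/16}.
\end{align*}
For large $\kappa$, both bounds give $O(X/L)$ after summing over the classes.

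\subsection{The smooth part}

Let $\mu_a(x)$ be the mean of $\Psi_a$ on the circle $|z|^2=x$. Let $I$ be an
interval, and let $w'$ have odd norm at most $2K^2W$. Apply Lemma 6 to
$u=z/w'$ in each thin annulus. By \eqref{eq:jumps} and the choice of $Y$,
\begin{equation}\label{eq:lattice}
\sum_{z\equiv a,\ w'\mid z,\ |z|^2\in I}\Psi_a(z)
=\frac{\pi}{16|w'|^2}\int_I\mu_a(x)\,dx+O\Big(\frac X{K|w'|^2}\Big).
\end{equation}
On the classes $a$ of odd norm, we detect $z\in\cV$ by M\"obius inversion over
the odd rational integers $k$ dividing $z$. The terms with $k>K$ number
$O(X/K)$ in all.

We first use this to show that
\begin{equation}\label{eq:meanzero}
\int_I\mu_a(x)\,dx\ll XK^{-\delta}.
\end{equation}
Take $w'=k$ in \eqref{eq:lattice} and sum over $k\le K$ with the M\"obius
weights. We see that it is enough to bound the sum of $\Psi_a$ over $z\in\cV$
with $z\equiv a$ and $|z|^2\in I$. For this use \eqref{eq:split}. The sum of
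$\widetilde f$ over this set is $O(X/K)$, by the definition of $f^0$. In the
sum of $\varphi^\flat$, whole cells contribute zero. The cells cut by the two
boundary circles contain $O(KM\cdot N^2/Q)=O(X/K)$ points. This proves
\eqref{eq:meanzero}.

In case (i), apply \eqref{eq:lattice} and \eqref{eq:meanzero} with
$w'=\mathrm{lcm}(k,w)$. We have $|w'|^2\ge k|w|^2$, because $w$ is primitive.
Summing over $w$ and $k\le K$, and including the terms with $k>K$, gives
$O(LXK^{-\delta})$. This completes the proof of (i).

In case (ii) we need an estimate for primes. For $P\le x\le X$, an integer $k$
with $|k|\le X$, and a class $a'$ modulo 4 of odd norm,
\begin{equation}\label{eq:hecke}
\sum_{\substack{w\textrm{ prime},\ w\equiv a'\\|w|^2\le x}}e^{ik\arg w}
=\tfrac12\,1_{k=0}\,\mathrm{Li}(x)+O\big(x\exp(-(\log X)^{1/25})\big).
\end{equation}
This follows in the standard way from the explicit formula and Coleman's
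zero-free region \cite{coleman}; compare \cite[Section 3]{jt}. That region,
for Hecke $L$-functions of $\mathbb Q(i)$ with fixed modulus and angular
frequency $k$, is
$$ \mathrm{Re}\,s\ge1-\delta(\log V)^{-2/3}(\log\log V)^{-1/3},\qquad
V=|k|+|\mathrm{Im}\,s|+16. $$

We may assume that $u\in\cV$. Then $uw\in\cV$ unless $\overline w\mid u$,
which happens for $O(X/W)$ pairs. So we may drop the factor $1_{\cV}$. Fix the
classes of $u$ and $w$ modulo 4.

On each thin annulus, replace $\Psi_a$ by its Fej\'er mean of order
$\lfloor U\rfloor$. The change is $O((J/U)^{1/2})$ outside the arcs of radius
$(JU)^{-1/2}$ around the jumps. By Lemma 6 and \eqref{eq:jumps}, the total
error is $O(LZX(Q/Y)^\delta)$. Next sort $|u|^2$ into $O(ZK)$ intervals of
relative length $1/(ZK)$. When deciding which thin annulus contains $uw$,
replace $|u|^2$ by an endpoint $U_j$ of its interval. This costs $O(LX/K)$.

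The constant Fourier coefficients contribute $\sum_w\mu_a(U_j|w|^2)$ for each
$u$. This is $O(WK^{-\delta})$, by \eqref{eq:hecke} with $k=0$,
\eqref{eq:meanzero} and partial summation.

For the other coefficients, fix $U_j$ and the thin annulus. Then $|w|^2$ runs
through a fixed interval, and the sum over $w$ equals $\Pi(\arg u)$, where
$$ \Pi(\vartheta)=\sum_{0<|k|\le U}c_k\Big(\sum_we^{ik\arg w}\Big)
e^{ik\vartheta},\qquad\sum_k|c_k|^2\ll1. $$
The arguments of the primitive $u$ with $|u|^2\le U$ are $1/U$-separated. So
the large sieve inequality and \eqref{eq:hecke} give
$$ \sum_u|\Pi(\arg u)|^2\ll UW^2\exp(-2(\log X)^{1/25}). $$
Hence $\sum_u|\Pi(\arg u)|\ll X\exp(-(\log X)^{1/25})$. There are $O(Z^2K)$
such sums, so their total is $O(X/L)$. Proposition 8 is proved.

\section{Sieving for prime hypotenuses}

We now prove Theorem 1. Implied constants may depend on $S$.

First we discard large costs. Suppose that $m\le X^{1/2}$ and that $n/m$ has a
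partial quotient larger than $R$. Then there is a reduced fraction $p/q$ with
$0\le p\le q\le X^{1/2}$ and $0<|qn-pm|\le X^{1/2}/(qR)$. Each value of
$qn-pm$ arises from $O(X^{1/2}/q)$ pairs $(m,n)$. So there are
$O(X\log X/R)$ such pairs in all. Take $R=(\log X)^3$. We see that all but
$O(X/\log^2X)$ triples have $\ell\ll(\log X)^4$, and hence
$|S|\le(\log X)^{O(1)}$.

We may therefore assume that $|E|\le(\log X)^{O(1)}$. Let $F$ be the indicator
of $\{z\in\cT:S(z)\in E\}$. It is an integral of the functions
$e(\theta\cdot S)$ over $\theta\in[0,1]^D$, with a weight bounded by $|E|$.
Since $F\mapsto\widetilde F$ is linear, Proposition 8 holds for
$\widetilde F$ with $X/L^{1/2}$ on the right. Moreover $|\widetilde F|\le1$.

Put $y_1=X^{1/3}P^{-2r}$ and $y_2=X^{1/2}P^{-2r}$. Sort the prime ideals of
$\Z[i]$ by their norms, and define:
\begin{itemize}
\item $R(z)=1$ if $z$ has no prime factor of norm at most $P$, and $R(z)=0$
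otherwise;
\item $\omega(z)$, the number of prime factors of $z$ with norm in $(P,y_1]$;
\item $H(z)$, one minus the number of prime factors with norm in $(y_1,y_2]$.
\end{itemize}
For $z\in\cA$ we have $|H(z)|\le2$, and
\begin{equation}\label{eq:sieve}
1_{z\textrm{ prime}}=R(z)H(z)\,1_{\omega(z)=0}
\end{equation}
unless $z$ is a product of three primes of norm greater than $y_1$, or of two
primes of norm greater than $y_2$. In these cases the smallest prime factor
has norm in $(y_1,X^{1/3}]$ or in $(y_2,X^{1/2}]$ respectively. By the
estimates of Chebyshev and Mertens, the number of exceptions is
$$ \ll\frac X{\log X}\cdot\frac{r\log P}{\log X}\ll X(\log X)^{-6/5}. $$

Apart from the $O(X/P)$ points divisible by the square of a prime of norm
greater than $P$, the right side of \eqref{eq:sieve} equals
$$ R(z)H(z)-\frac14\sum_{\substack{uw=z,\ w\textrm{ prime}\\P<|w|^2\le y_1}}
\frac{R(u)H(u)}{1+\omega(u)}. $$
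Multiply by $\widetilde F(z)$ and sum over $z$. The second term is negligible,
by part (ii) of Proposition 8.

In the first term use Brun's pure sieve. That is, replace $R(z)$ by the sum of
the M\"obius function over the ideals $\mathfrak d\mid z$ with at most $r$
prime factors, all of norm at most $P$. The error is at most the number of
such squarefree divisors with exactly $r+1$ prime factors. Its sum over $z$ is
$$ \ll X(\log\log X)^{r+1}/(r+1)!\ll X/\log^2X. $$
Now expand $H$. What remains is a combination, with coefficients $\pm1$, of
sums of $\widetilde F$ over the multiples of distinct ideals $\mathfrak d$ and
$\mathfrak{dp}$. These ideals have norm at most $P^ry_2\le X^{1/2}/P$. Those
that divide a point of $\cV$ have admissible generators. So part (i) applies,
and we conclude that
$$ \sum_{z\textrm{ prime}}\widetilde F(z)\ll X(\log X)^{-6/5}. $$

Consider one of the $K$ annuli, with $|z|^2$ in an interval of length
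$x=X/(2K)$, and one class modulo 4 of odd norm. It contains $x/(2\pi)$ points
of $\cV$, by M\"obius inversion. It contains $x/(2\log X)$ primes, by
\eqref{eq:hecke}. Both counts have relative error $O(1/\log X)$. By the
definition of $F^0$, it follows that
$$ \sum_{z\in\cA\textrm{ prime}}F(z)
=\frac\pi{\log X}\sum_{z\in\cA}F(z)+O\big(X(\log X)^{-6/5}\big). $$
This holds uniformly in $E$. Sum it over dyadic ranges, and divide by the same
formula for $E=\Z^D$. Theorem 1 is proved.

\section{The limit laws}

By Theorem 1, it is enough to prove Theorems 2 and 4 for $\PP_X$.

\subsection{Comparison with a random point}

Let $t\in(0,1)$ be the slope of a uniformly random direction in $\cC$. Put
$V=\log\log X$ and $M=X/V$, and let $A_{\bd}\in\cD(M,V^{1/4})$. The set
$\{v\in\cC:|A_{\bd}v|^2\le X\}$ is convex, lies in a disc of radius
$O(V^{1/2})$ about the origin, and has area $\gg V^{3/4}$. By M\"obius
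inversion, the number of points of $\cT$ in it is asymptotic to $4/\pi^2$
times its area, uniformly in $\bd$.

We can therefore couple $t$ with a triple $z$ of law $\PP_X$ so that, with
probability $1-o(1)$, both expansions begin with the same complete word $\bd$,
and
\begin{equation}\label{eq:coupling}
M<m(\bd)^2\le V^{1/4}M,\qquad z=A_{\bd}v,\qquad|v|^2\ll V.
\end{equation}

\paragraph{Proof of Theorem 4.} Let $q_j(t)$ be the continued fraction
denominators of $t$. By section 2.1 and \eqref{eq:coupling}, $s(z)$ differs by
$O(\log V)$ from the least $j$ with $q_j(t)^2>M$. The central limit theorem of
Ibragimov and Philipp \cite[Chapter 3]{ik} holds for any absolutely continuous
law of $t$. It says that $(\log q_j-\lambda_0j)/\sqrt j$ is asymptotically
normal with variance $\sigma_0^2>0$, where $\lambda_0=\pi^2/(12\log2)$. The
least $j$ is at most $j_0$ exactly when $\log q_{j_0}>\frac12\log M$. This
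gives the theorem, with $\sigma^2=\sigma_0^2/(2\lambda_0^3)$.
\qed

\subsection{The length}

The map $G$ has full branches, uniform expansion and bounded distortion. So it
is a mixing Gibbs--Markov map, with invariant probability
$\mu=h(t)\,dt/\log2$. Let $\ell_n(t)$ be the total length of the first $n$
blocks of $t$. Kac's formula gives, for $\phi\ge0$,
\begin{equation}\label{eq:kac}
\int\sum_{j<\ell_1}\phi\circ\hat T^j\,d\mu
=\frac1{\log2}\int_0^1\phi(t)\,\frac{dt}{t(1-t)}.
\end{equation}
In the variable $x=t/(1-t)$ the measure on the right is $dx/x$. Taking
$\phi=\log|\hat T'|$, we find that $\lambda=\int\log|G'|\,d\mu$ satisfies
$$ \lambda\log2=2\int_0^{1/2}\log\frac{1+x}{1-x}\,\frac{dx}x
+2\int_{1/2}^\infty\log\Big(1+\frac1x\Big)\frac{dx}x=\frac{\pi^2}2. $$

The expansion begins with exactly $k$ 1's when $1/(2k+2)<x<1/(2k)$, and with
exactly $k$ 3's when $k<x<k+1$. By \eqref{eq:kac}, the expected number of runs
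of length at least $k$ in the first block is $\beta\log(1+1/k)$, where
$\beta=2/\log2$. By \eqref{eq:runs}, the number of runs in a block has an
exponential tail, and the expected number of pairs of runs of length at least
$k$ is $O(k^{-2})$. So, outside a set of measure $O(k^{-4/3})$, $\ell_1$
exceeds the longest run in the first block by $O(k^{2/3}\log k)$. Hence
$$ \mu(\ell_1>k)=\beta/k+O(k^{-5/4}). $$

By the stable limit theorem of Aaronson and Denker \cite{ad}, sums of such an
observable over a mixing Gibbs--Markov map have the limit law of the
corresponding independent sums. Thus, for some constant $B_0$,
\begin{equation}\label{eq:stable}
\ell_n/(\beta n)-\log n-B_0
\end{equation}
converges in distribution to the law with density $\varrho$. This remains true
for any absolutely continuous law of $t$ \cite{eagleson}.

If $\bd$ consists of the first $n$ blocks of $t$, then $\log m(\bd)^2$ is,
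within $O(1)$, the $n$-th Birkhoff sum of $\log|G'|$. By exponential mixing,
this sum has variance $O(n)$. So, with probability $1-o(1)$, the number of
blocks in \eqref{eq:coupling} lies between the integers $n_\pm$ nearest to
$\lambda^{-1}\log X\pm(\log X)^{2/3}$. In that case
$$ \ell_{n_-}(t)\le\ell(z)\le\ell_{n_+}(t)+O(V^{1/2}). $$
Since $\beta/\lambda=4/\pi^2$, \eqref{eq:stable} shows that $(\ell-a_X)/b_X$
converges in distribution to $\varrho$, with $B=B_0-\log\lambda$.

It remains to pass to total variation. Fix a small $\epsilon>0$, and put
$k_0=\lfloor\epsilon\log X\rfloor$ and $R=\lceil\sqrt\epsilon\log X\rceil$.
Given the earlier blocks of $t$, the next block contains a run of $R$ 1's with
probability $\gg1/R$. So $z$ has a run of at least $R$ 1's or 3's, with
probability $1-O(\sqrt\epsilon)-o(1)$.

For $0\le k<k_0$, lengthen the first of the longest such runs by $k$. This map
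is injective and adds $k$ to $\ell$. By \eqref{eq:positive}, it multiplies
$|z|$ by at most $1+k/R$. Therefore
$$ \PP_X(\ell\in E)\le\PP_X(\ell\in E+k)+O(\sqrt\epsilon)+o(1), $$
uniformly in $E\subset\Z$. Average over $k$. The law of $\ell$ is then within
$O(\sqrt\epsilon)+o(1)$, in total variation, of the law
$$ j\mapsto\PP_X(j\le\ell<j+k_0)/k_0 . $$
By the convergence in distribution, $b_X$ times this quantity is uniformly
within $o(1)$ of the mean of $\varrho$ over the interval of length
$\pi^2\epsilon/4$ starting at $(j-a_X)/b_X$. Scheff\'e's lemma turns this into
convergence in $\ell^1$. Letting $\epsilon\to0$ completes the proof of
Theorem 2.

\paragraph{Proof of Corollary 3.} The first statement is immediate from
Theorem 2. For the second, let $E$ be the set of levels with no prime
hypotenuse. Then $\PP'_X(\ell\in E)=0$ for every $X$. Since $\varrho$ is
bounded below on $[0,1]$, Theorem 2 gives $|E\cap[a_X,a_X+b_X]|=o(b_X)$. The
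function $a_X$ is continuous and tends to infinity, and $b_X=o(a_X)$. So a
half-line can be tiled by such intervals, and $E$ has density zero.
\qed

\section{Some open problems}

The error term in Theorem 1 comes from the exceptions to \eqref{eq:sieve},
which lie just beyond the ranges of Proposition 8. It is much weaker than the
power saving known for digits in an integer base \cite{mr}. It is also too
weak to isolate a single level of the tree, which has probability of order at
most $1/\log X$ in the limit law. We expect, but have not proved, that
\emph{every} level contains a prime hypotenuse.

A harder problem is to count the prime hypotenuses among the $3^k$ triples on
level $k$. Most of those triples lie in a sparse subset of the plane, about
which Theorem 1 says nothing. Finally, Romik also asked for the mean and
variance of the length. These are sensitive to rare long runs, and we have not
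studied them here.

\end{document}
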